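# Star-shaped hypersurfaces without elliptic closed characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth star-shaped hypersurface in $\mathbb R^6$ on which every closed characteristic has a Floquet multiplier off the unit circle. This disproves the conjecture that every Reeb flow on the standard contact sphere has an elliptic closed orbit. We also construct a $C^3$ star-shaped hypersurface in $\mathbb R^4$ whose closed characteristics are all hyperbolic. Together these give $C^3$ counterexamples in $\mathbb R^{2n}$ for every $n\ge2$.

## 1. Introduction

A closed connected hypersurface in $\mathbb R^{2n}$ is *star-shaped* if it is transverse to the radial vector field. The characteristic flows on such hypersurfaces are exactly the Reeb flows on the standard contact sphere. The *multipliers* of a closed orbit are the eigenvalues of its linearized return map. The orbit is *elliptic* if all multipliers lie on the unit circle (degenerate orbits are allowed), and *hyperbolic* if none does.

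The search for stable periodic orbits goes back to Poincaré. In this setting it takes the following form.

**Conjecture.** *Every star-shaped hypersurface in $\mathbb R^{2n}$ carries an elliptic closed characteristic.*

Çineli, Ginzburg and Gürel [CGG, Remark 1.4] record this conjecture as wide open in November 2026. See [AM] for its history, which begins with the convex case. An elliptic orbit is known to exist in the following cases:

- pinched convex hypersurfaces (Ekeland [E]);
- centrally symmetric hypersurfaces that are convex (Dell'Antonio–D'Onofrio–Ekeland [DDE]) or dynamically convex (Abreu–Macarini [AM]);
- hypersurfaces with finitely many prime closed orbits that are convex (Long–Zhu [LZ]) or dynamically convex, in which case there are at least two [CGG].

In dimension four, Frauenfelder and Moreno [FM] showed that doubly symmetric orbits are never negative hyperbolic. They deduced that a collection of such orbits with negative SFT-Euler characteristic contains an elliptic one.

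All of these results use convexity or symmetry. We show that some such hypothesis is necessary.

**Theorem A.** *There is a $C^\infty$ star-shaped hypersurface in $\mathbb R^6$ with no elliptic closed characteristic. The same holds in $\mathbb R^{6k}$ for every $k\ge1$.*

**Theorem B.** *There is a $C^3$ star-shaped hypersurface in $\mathbb R^4$ all of whose closed characteristics are hyperbolic. For every $n\ge2$ there is a $C^3$ star-shaped hypersurface in $\mathbb R^{2n}$ with no elliptic closed characteristic.*

We do not settle the conjecture for convex hypersurfaces, nor the $C^\infty$ case when $3\nmid n$.

**Outline.** The billiard in a hyperbolic 3-manifold with geodesic boundary can be smoothed to a Reeb flow without elliptic orbits, on the boundary of a subcritical Weinstein domain (§2). Two 2-handles turn this domain into the ball. The main step is to attach them without creating elliptic orbits. For this we construct four-dimensional Weinstein handles, together with a Hamiltonian whose closed orbits are hyperbolic on *every* level (§3). Section 4 assembles the pieces. Theorem B uses a separate self-similar construction (§5).

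**Conventions.** We write $\lambda$ for the canonical form on a cotangent bundle and set $i_{X_H}\omega=-dH$. If $Z$ is the Liouville field of a primitive $\beta$ of $\omega$, then $\beta(X_H)=dH(Z)$. A *Lyapunov function* for $Z$ is a Morse function for which $Z$ is gradient-like. On a compact Liouville domain, such a function can be modified near the boundary to be constant on it, so the domain is Weinstein. On $\mathbb C$ we write $z=\sqrt{2I}\,e^{i\varphi}$. Other notation is local to its section unless we refer back to it.

**Lemma 1.** *Suppose a submersion maps a vector field $Y$ to a vector field $Y'$. Suppose it maps a closed orbit of $Y$ to a non-elliptic closed orbit of $Y'$, or to a hyperbolic zero of $Y'$. Then this orbit of $Y$ is not elliptic.*

*Proof.* Let $T$ be the period. The linearized time-$T$ map of $Y'$ is a quotient of that of $Y$, and it has an eigenvalue off the unit circle. ∎

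**Lemma 2.** *If $\mathbb R^{2n_1},\dots,\mathbb R^{2n_k}$ contain $C^r$ star-shaped hypersurfaces without elliptic closed characteristics, then so does their product.*

*Proof.* Write the hypersurfaces as $\{H_j=1\}$ with $H_j$ homogeneous of degree two. Let $\psi$ be smooth and nondecreasing, with $\psi=0$ near $0$ and $\psi(s)=s$ for $s\ge 1/(2k)$. At each point of $\{\sum_j\psi(H_j)=1\}$, some $H_j$ is at least $1/k$. Hence this is a $C^r$ star-shaped hypersurface. Each $H_j$ is conserved, so Lemma 1 applies to the projection onto that factor. ∎

It therefore suffices to prove the first sentence of each theorem.

## 2. A billiard without elliptic orbits

Let $Q$ be the exterior of Thurston's knotted $\theta$-graph in $S^3$ [T, §3.3]. It has a hyperbolic metric with totally geodesic boundary $(\Sigma,g_0)$ of genus two. Let $\gamma_1,\gamma_2\subset\Sigma$ be meridians of two edges of the graph. They are disjoint, and their union does not separate $\Sigma$. Attaching 2-handles to $Q$ along them gives $S^3$ minus a ball. Thus
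$$Q\cup_{\gamma_1}D^2\cup_{\gamma_2}D^2\quad\text{is contractible.}\tag{1}$$

A *tube* over a contact manifold $(Y,\sigma)$ is $Y\times\{I\le I_0\}$ with the form $\sigma+I\,d\varphi$. Its *axis* is $\{I=0\}$. Let $B$ be the unit cotangent bundle of $(\Sigma,g_0)$.

**Proposition 3.** *There is a six-dimensional Weinstein domain $X_0\simeq Q$, with all critical points of index at most $2$, whose contact boundary $M_0$ has a contact form with these properties:*

1. *It has no elliptic closed orbit.*
2. *It contains a tube over $(B,\lambda)$, and the map $B\to X_0\simeq Q$ is the projection $B\to\Sigma\subset Q$.*

*Proof.* **The quotient.** Let $DQ$ be the double of $Q$, and $\iota$ its reflection. On a collar $|r|\le r_0$ of $\Sigma$ the metric is $dr^2+\cosh^2r\,g_0$. Let $\rho$ be the momentum conjugate to $r$, and let $p\in T^*\Sigma$. Over the collar, the unit codisc bundle is
$$|p|^2\le F:=(1-\rho^2)\cosh^2r,$$
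and $\iota$ acts by $(r,\rho)\mapsto(-r,-\rho)$.

Put $\rho+ir=2\sqrt I\,e^{i\varphi/2}$ and $z=x+iy=\sqrt{2I}\,e^{i\varphi}$. Then
$$d\rho\wedge dr=dI\wedge d\varphi,\qquad \rho\,dr=I\,d\varphi+\tfrac12d(|z|y),\qquad r\rho=|z|y,\qquad \rho^2-r^2=2|z|x.$$
The coordinates $(p,z)$ make $T^*DQ/\iota$ a smooth symplectic manifold.

**The Weinstein structure.** Choose a function $h$ on $Q$ that equals $-r^2$ on the collar, is smaller elsewhere, and is Morse without local maxima in the interior. Extend it evenly to $DQ$. Fix an auxiliary invariant metric equal to $dr^2+g_0$ on the collar, and let $P$ be the pairing of a covector with $\nabla h$.

For small $\varepsilon>0$, the Liouville field of $\lambda-\varepsilon\,dP$ is outward transverse to the unit cotangent bundle of $DQ$. Away from $\Sigma$, the squared auxiliary norm plus $h$ is a Lyapunov function for it. Over the collar, the form and the function are
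$$\lambda_\Sigma+I\,d\varphi+k\,d(|z|y),\qquad |p|^2+2|z|x,\qquad\text{where } k=\tfrac12+2\varepsilon .$$

In both expressions replace $|z|$ by a smooth positive radial function $R\ge|z|$, with $0\le R'\le1$ and $R=|z|$ for $|z|\ge\delta$. The new Liouville field is
$$Z=p\,\partial_p+\big(\tfrac x2+k\,\partial_y(Ry)\big)\partial_x+\big(\tfrac y2-k\,\partial_x(Ry)\big)\partial_y ,$$
and
$$Z(Rx)=(R+|z|R')\big(\tfrac x2+kR\big)>0 .$$
So we have a smooth Liouville form and a Lyapunov function on $T^*DQ/\iota$. The critical points are the interior critical points of $h$, with the same indices.

**Inserting a disc.** The set $\{|r|\ge r_0/2\}$ is simply connected in the punctured $z$-plane. Hence there is a closed 1-form on the punctured plane that vanishes on this set and equals $d\varphi$ near $0$. It defines a symplectic vector field equal to $-\partial_I$ near $0$. Let $\psi_a$ be its time-$a$ map, for small $a>0$, on a neighbourhood of $\{F\ge0\}$. Put $F_a=F\circ\psi_a$ for $I>a$.

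The function $F$ is analytic in $(I,\varphi)$ across $I=0$, where it equals $1$. So $F_a$ extends smoothly over $\{I\le a\}$ by
$$F_a=1+\chi(I/a)\big(F(I-a,\varphi)-1\big),$$
where $\chi=0$ on $[0,\frac14]$ and $\chi=1$ on $[\frac12,\infty)$. Define $X_0$ by $|p|^2\le F_a$ over the collar, and as the unit codisc bundle elsewhere.

On $|z|\le\delta$ we have $F_a=1+O(\delta^2)$ and $dF_a=O(\delta)$, uniformly for small $a$. The $z$-component of $Z$ is $O(\delta)$ there. Hence $Z(|p|^2-F_a)=2+O(\delta^2)$ on this part of $M_0=\partial X_0$. Fix $\delta$ so small that this is positive. On the rest of $M_0$, transversality holds for $a=0$, and so for small $a$.

Thus $X_0$ is a Weinstein domain. Its skeleton is the spine of $Q$ defined by $h$, so the projection $X_0\to DQ/\iota=Q$ is a homotopy equivalence.

**Dynamics.** Since $F_a=1$ on $\{I=a\}$, the part $\{I\le a\}$ of $M_0$ is invariant. Near this part, the characteristic flow projects to the geodesic flow on $B$, up to time change. Lemma 1 excludes elliptic orbits there. The map $\mathrm{id}\times\psi_a$ identifies the remaining characteristics with the geodesics in $(S^*DQ\setminus S^*\Sigma)/\iota$. The closed ones are hyperbolic.

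On $\{I\le a/4\}$ the contact form is $\lambda|_B+I\,d\varphi+d(kRy)$. Cut off the function $kRy$ near $z=0$. This deformation keeps the form contact and does not change the Reeb field. By Gray's theorem the contact structure changes by an isotopy. We now have a tube near $z=0$. ∎

## 3. Weinstein handles with hyperbolic levels

On each energy level, the construction in this section is a surgery in the spirit of Handel–Thurston, Goodman and Foulon–Hasselblatt [HT, G, FH]. The critical point is inserted by the focus–focus gluing of integrable systems [V].

Orbits passing near the critical point undergo unbounded shears of both signs, which would normally destroy hyperbolicity. We compensate by placing the critical point on the unstable manifold of a short closed geodesic.

### 3.1. Set-up

Choose a hyperbolic metric $g$ on $\Sigma$ in which $\gamma_1,\gamma_2$ are geodesics of small length $\ell=2\pi\kappa$. They have disjoint collars
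$$|x|\le4,\qquad g=dx^2+\cosh^2x\,d\theta^2,\qquad \theta\in\mathbb R/\ell\mathbb Z .$$
Write covectors over the collars as $y\,dx+J\,d\theta$. Since $\gamma_1\cup\gamma_2$ does not separate, there is a closed 1-form $\eta$ with periods in $\ell\mathbb Z$ that equals $d\theta$ on both collars.

Let $t:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,2]$ and to $0$ far out, with $|t'|\sup|\eta|\le\frac12$. Define $G:T^*\Sigma\to[0,\infty)$ implicitly by
$$|p-t(G)\eta|_g=G .$$
Then $G$ is smooth and has no critical points where it is positive. Each level $\{G=E\}$, $E>0$, is a circle bundle translated by a closed form. It therefore carries the geodesic flow of $g$, up to time change.

Over a collar, $J$ is conserved and
$$\dot x=\frac yD,\qquad \lambda(X_G)=\frac1D\Big(y^2+\frac{J(J-t)}{\cosh^2x}\Big),\qquad D=G+\frac{t'\,(J-t)}{\cosh^2x}\in\Big[\frac G2,\frac{3G}2\Big].\tag{2}$$

Let $\Omega=\{(E,J):E\ge\frac9{10},\ |J|\le\frac E{10}\}$. If $(G,J)=(E,J)\in\Omega$ and $x\ge1$, then $|J-t|/\cosh x\le0.8E$, and so $|y|\ge0.6E$.

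Over the $i$-th collar, let $W_i$ be the box swept out during the time $0\le\tau\le1$ by the section $\{x=1,\ y>0,\ (G,J)\in\Omega\}$. By (2),
$$W_i\subset\{1\le x\le3,\ y\ge\tfrac12,\ |J|\le y/6\},\qquad \lambda(X_G)\ge G/6\ \text{ on }W_i.\tag{3}$$
Let $\vartheta$ be the initial value of $\theta$. In the coordinates $(E,J,\tau,\vartheta)$ on $W_i$,
$$\omega=dE\wedge d\tau+dJ\wedge d\vartheta,\qquad G=E .$$

**Proposition 4.** *If $\ell$ is small enough, one can replace the boxes $W_i$ by pieces $N_i$ to obtain an exact symplectic manifold $(V,\beta)$ with a proper function $G$. Outside the $N_i$, the form is $\lambda$ and the function is unchanged. Moreover:*

1. *In $\{G>0\}$, every closed orbit of $X_G$ is hyperbolic in its level. The only zeros of $X_G$ are two hyperbolic zeros $o_i\in N_i$.*
2. *On $N_i$, the function $G$ is Lyapunov for the Liouville field $Z$ of $\beta$, and $o_i$ has index $2$.*
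3. *Outside a compact set, $dG(Z)=G$.*
4. *The rotations of the $i$-th collar extend over $N_i$ and preserve $\beta$ and $G$.*

The proof occupies the rest of this section. We drop the index $i$.

### 3.2. The symplectic piece

Put $c=(E-1)+iJ$. Fix a continuous function $S$ on $\Omega$, smooth off the ray $c\in[0,\infty)$, with these properties:

- $S+2\pi\min(J,0)$ is smooth across the open ray;
- $S=\operatorname{Re}(c\log c-c)$ near $c=0$, where $0<\arg c<2\pi$;
- $S=0$ near $\partial\Omega$;
- $S$ is homogeneous of degree one in $(E,J)$ for $E\ge2$.

The jump condition is affine, so a partition of unity produces such an $S$. It does not depend on $\ell$.

The quantities $S_E$, $S_{JJ}$, $JS_J-S$ and $S_J \bmod 2\pi$ are smooth for $c\ne0$. For a constant $C$,
$$S_E\le C,\qquad |JS_J-S|\le CE,\qquad |S_{JJ}|\le C/|c| .\tag{4}$$

Assume $C\kappa<1$, and interpret $S_E$ as $-\infty$ at $c=0$. In two copies of $\Omega\times\mathbb R\times\mathbb R/\ell\mathbb Z$, take
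$$N_-=\{0\le\tau_-\le1-\kappa S_E\},\qquad N_+=\{\kappa S_E\le\tau_+\le1\}.$$
Glue them over $c\ne0$ by the symplectomorphism
$$\tau_+=\tau_-+\kappa S_E,\qquad \vartheta_+=\vartheta_-+\kappa S_J .$$

Near $c=0$, put $u=e^{(\tau_+-i\vartheta_+)/\kappa}$ and $v=e^{-(\tau_--i\vartheta_-)/\kappa}$. The gluing becomes $uv=c$, and $\omega=\kappa\operatorname{Re}(dv\wedge du)$. So this part of $N_-\cup N_+$ is
$$\{|u|\le e^{1/\kappa},\ |v|\le1,\ |uv|\text{ small}\}\setminus\{0\}\subset\mathbb C^2 .$$
Add the origin $o$ and call the result $N$. Near $o$ we have $G=1+\operatorname{Re}(uv)$ and $X_G=(u,-v)/\kappa$. Thus $o$ has index $2$ and is a hyperbolic zero.

The boundary of $N$ consists of the entry face $\tau_-=0$, the exit face $\tau_+=1$, and the sides over $\partial\Omega$. The coordinates identify a neighbourhood of $\partial N$ with a neighbourhood of $\partial W$. We use this identification to replace $W$ by $N$.

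### 3.3. The Liouville form

Each $N_\pm$ is homotopy equivalent to a circle. Their intersection is homotopy equivalent to a torus, whose first real cohomology has basis $d\vartheta_-,d\vartheta_+$. By Mayer–Vietoris, and since adding a point in dimension four does not affect these groups, $H^1(N;\mathbb R)=H^2(N;\mathbb R)=0$. So $\omega$ has a primitive on $N$.

The group $H_1(\partial N)$ is generated by the circle $\{c=0,\ \tau_-=0\}$. This circle bounds the Lagrangian disc $\{u=0\}$, so every primitive has period zero on it. So does $\lambda$, because $J=0$ there. Hence there is a primitive $\beta_0$ on $N$ that equals $\lambda$ near $\partial N$. We average it over the rotations.

**Crossing orbits have positive action.** On the old box, write $\lambda=J\,d\vartheta-\tau\,dE+dh$, with $h$ independent of $\vartheta$. The primitives $\mu_\pm=J\,d\vartheta_\pm-\tau_\pm dE$ vanish on $X_G$ and satisfy
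$$\mu_+-\mu_-=\kappa\,d(JS_J-S).$$
Write $\beta_0=\mu_\pm+dh_\pm$ on $N_\pm$. Normalize so that $h_-=h$ near the entry face and sides, and $h_+=h$ near the exit face and sides. Then $h_--h_+=\kappa(JS_J-S)$. For small $\kappa$, (3) and (4) show that an orbit crossing $N$ has action
$$\int\beta_0=h|_{\tau=1}-h|_{\tau=0}+\kappa(JS_J-S)\ \ge\ \Big(\frac16-C\kappa\Big)E>0 .\tag{5}$$

**Pointwise positivity.** Near $o$, let $\beta_{\rm st}$ be the primitive with Liouville field $Z=(u/2+\bar v,\ v/2+\bar u)$. It is rotation invariant, and
$$dG(Z)=\operatorname{Re}(uv)+|u|^2+|v|^2\ge\tfrac12(|u|^2+|v|^2).$$
We seek an invariant function $\psi$, vanishing near $\partial N$, such that $\beta=\beta_0+d\psi$ satisfies
$$\beta(X_G)>0\text{ off }o,\qquad \beta=\beta_{\rm st}\text{ near }o,\qquad \beta(X_G)=E\text{ for large }E .$$
Since $E$ and $J$ are conserved, solutions over open subsets of $\Omega$ can be patched by a partition of unity in $(E,J)$. There are three cases.

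- *Near a value $c\neq0$.* Modulo rotation, the fibre is a single orbit segment. Its action is positive by (5), and $\beta_0(X_G)>0$ near its ends. So $\psi$ exists on this fibre, and hence on nearby fibres.

- *Near $c=0$.* Modulo rotation, the fibre consists of $o$, one incoming orbit and one outgoing orbit. Letting $c\to0$ in (5) shows that their actions have positive sum. Write $\beta_{\rm st}=\beta_0+d\psi_0$ near $o$. Adding a constant to $\psi_0$ transfers action from one orbit to the other, so we can make both actions positive. Now extend $\psi_0$ from a small neighbourhood of $o$ along both orbits, keeping $\beta(X_G)>0$. By compactness, the inequality persists on nearby fibres.

- *For large $E$.* Here $\lambda=E\,d\tau+J\,d\vartheta$ on the old box. By homogeneity of $S$, the forms $E\,d\tau_\pm+J\,d\vartheta_\pm$ agree on the overlap, and we take them as $\beta$. The difference from $\beta_0$ is closed and vanishes near the boundary, which is connected and carries the first homology. So it is $d\psi$ with $\psi=0$ near the boundary.

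This proves parts 2, 3 and 4.

### 3.4. Hyperbolicity

Identify the old level $\{G=E\}$ with the unit cotangent bundle of $g$. The Clairaut constant of a geodesic in the collar is $\nu=(J-t(E))/E$.

Passing through $N$ instead of $W$ has the following effect on return maps. When a geodesic crosses $x=1$ outwards with $(E,J)\in\Omega$, it is rotated by $\kappa S_J$ in the $\theta$-direction. Call this a *kick*. No closed orbit lies entirely in $N$, and closed orbits without kicks are hyperbolic closed geodesics.

Describe transverse variations by normal Jacobi fields $j$, with coordinates $\xi_\pm=j\pm j'$. The time-$T$ geodesic flow acts by $\operatorname{diag}(e^T,e^{-T})$. Along a unit speed geodesic in the collar, $U=\sinh x$ satisfies
$$U''=U,\qquad U'^2-U^2=1-\nu^2 .$$
The Killing field $\partial_\theta$ has normal component $\pm U'$, so it corresponds to the vector $k=\pm(U'+U,\ U'-U)$. Since $\nu$ generates the rotations, $d\nu(\xi)=\pm\frac12(k_-\xi_+-k_+\xi_-)$. The derivative of a kick is
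$$\xi\longmapsto\xi+\kappa E\,S_{JJ}\;d\nu(\xi)\,k .\tag{6}$$

At a kick, $U>0$ and $U'>0$. If $\nu^2=1$, the orbit is backward asymptotic to the core geodesic inside $0<x<1$, so it is not closed. This case includes $c=0$, where $\nu=-1$.

Otherwise, follow the orbit backwards inside $0\le x\le1$ until $U=0$ or $U'=0$. At that moment
$$k_+^2=k_-^2=|1-\nu^2| .$$
Rotation by a function of $\nu$ commutes with the geodesic flow in the collar. So we may apply the kick at that moment instead. There the matrix (6) differs from the identity by entries of size at most $\kappa E\,|S_{JJ}|\,|1-\nu^2|$.

We claim this is at most $5C\kappa$.

- If $E\ge2$, then $|1-\nu^2|\le1$ and $E\le2|c|$, so (4) gives the claim.
- If $E\le2$, then $t=1$. Hence $|1-\nu|\le3$ and
$$E\,|1+\nu|=|E-1+J|\le\sqrt2\,|c| .$$
This cancels the singularity of $S_{JJ}$ in (4) and gives the claim.

Between two of these moments the geodesic travels out to $x=4$, which takes time at least $3$. So the linearized return map of a kicked closed orbit is a product of matrices
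$$\operatorname{diag}(e^T,e^{-T})\,(\mathrm{Id}+O(\kappa)),\qquad T\ge3,$$
with a uniform error bound. For small $\kappa$, each factor preserves the cone $|\xi_-|\le|\xi_+|$ and at least doubles $|\xi_+|$ on it. The product is therefore hyperbolic. This completes the proof of Proposition 4. ∎

## 4. Proof of Theorem A

We use the following observation. Let $\beta$ be a Liouville form and $G$ a positive function on the same manifold. On its product with a circle, $(\beta+d\varphi)/G$ is a contact form with Reeb field
$$X_G+\big(G-\beta(X_G)\big)\partial_\varphi .\tag{7}$$
This projects to $X_G$, so Lemma 1 applies.

Removing the axis from a tube over $(Y,\sigma)$ and putting $s=1/I$ gives a form of this type, namely $(s\sigma+d\varphi)/s$. Conversely, such an end is compactified by adding an axis. We allow $\varphi$ to have any period.

### Step 1. Preparing the tube

The punctured tube of Proposition 3 is
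$$\{|p|_{g_0}\ge1/I_0\}\times S^1\subset T^*\Sigma\times S^1,\qquad\text{with the form }\ \frac{\lambda+d\varphi}{|p|_{g_0}} .$$
Join $g_0$ to $g$ by a path $g(s)$ of hyperbolic metrics that varies slowly in $\log s$. Take it equal to $g_0$ near $s=1/I_0$ and to $g$ for large $s$. Replace the denominator by the function $s$ defined by $|p|_{g(s)}=s$.

Near the axis, this multiplies the form by $|p|_{g_0}/|p|_g$, which is a smooth function on $B$. So the new form is smooth and defines the same contact structure. Every level of $s$, and also the axis, carries a hyperbolic geodesic flow. Hence there are still no elliptic orbits.

Divide $p$ and $\varphi$ by $2\pi m/\ell$, with $m$ a large integer. Then $\varphi$ has period $\ell/m$, and the region where the form is $(\lambda+d\varphi)/|p|_g$ contains $\{|p|_g\ge e_0\}$, where $e_0=1/100$.

Next change coordinates by $(p,\varphi)\mapsto(p+\eta,\ \varphi-\int\eta)$. This is well defined because $\eta$ has periods in $\ell\mathbb Z$, and it preserves $\lambda+d\varphi$. We obtain
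$$M_0=M_{\rm core}\ \cup\ \big(\{|p-\eta|_g\ge e_0\}\times S^1\big)\ \cup\ \text{axis},$$
with the form $(\lambda+d\varphi)/|p-\eta|_g$ on the middle piece. The compact piece $M_{\rm core}$ is invariant and has no elliptic orbit.

### Step 2. The new Reeb flow

Take $(V,\beta,G)$ from Proposition 4. By part 3, the end of $V$ is the symplectization of a high level $B'$ of $G$, so we can add an axis $B'$. Define
$$M=M_{\rm core}\ \cup\ \big(\{G\ge e_0\}\times S^1\big)\ \cup\ B',$$
with the form $(\beta+d\varphi)/G$ on the middle piece. Near the level $e_0$ we have $G=|p-\eta|_g$ and $\beta=\lambda$. So this is a smooth contact form on a closed 5-manifold.

All three pieces are invariant. By Step 1, formula (7), Lemma 1 and part 1 of Proposition 4, **the Reeb flow on $M$ has no elliptic closed orbit.** It remains to identify $M$ with the standard contact sphere.

### Step 3. A Weinstein cobordism from $M_0$ to $M$

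**A Lyapunov function on $V\setminus\Sigma$.** Here $\Sigma$ denotes the zero section. Let $O\subset T^*\Sigma$ be the union of the two sets $\{1\le x\le3,\ y\ge\frac12,\ |J|\le y/6\}$ and the complement of a large open disc bundle. It contains the boxes $W_i$ and is preserved by outward fibre dilations. By (2), $G$ strictly increases along fibre rays in $O$.

Over a neighbourhood of $\{1\le x\le3\}$, the set $\{G\le e_0\}$ lies in $\{|y|<|J|\}$. So there is a smooth positive function $n$ on $T^*\Sigma\setminus\Sigma$, homogeneous of degree one, with
$$n<1\text{ on }\{G\le e_0\},\qquad n>2\text{ on }O ,$$
after enlarging the disc bundle if necessary.

Choose $\Lambda$ with $\Lambda G>2$ on $O$. There is a function $f$, with positive derivative along fibre rays, that equals $n$ on $\{n\le2\}$ and $\Lambda G$ on $O$. To construct it, interpolate near each ray and patch by a partition of unity on the space of rays. Extend $f$ by $\Lambda G$ over the $N_i$. By Proposition 4, $f$ is a Lyapunov function on $V\setminus\Sigma$, and its only critical points are $o_1$ and $o_2$.

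Under the Liouville flow, the stable disc of $o_i$ stays over the $i$-th collar and is rotation invariant. It therefore meets $Y=\{n=1\}$ in a rotation orbit, which projects to a curve parallel to $\gamma_i$.

**A tube over $Y$.** In $M_0$, let $\mathcal T$ be the union of $\{n\ge1\}\times S^1$ and the axis. Use the coordinates $p/n(p)\in Y$, $I=1/n(p)$ and $\varphi$ on it.

These are smooth tube coordinates at the axis. Indeed, write $p=b/I_{\rm old}+\eta$ with $|b|_g=1$. Then
$$\frac p{n(p)}=\frac{b+I_{\rm old}\eta}{n(b+I_{\rm old}\eta)},\qquad I=\frac{I_{\rm old}}{n(b+I_{\rm old}\eta)},$$
and the angle has changed by a circle-valued function on $\Sigma$. Choose a defining contact form on $M_0$ that equals $\lambda|_Y+I\,d\varphi$ on $\mathcal T$.

**The cobordism.** Let $k\ge0$ be a smooth function of $I$ with $k'<0$ on $[0,\frac12)$, with $k=0$ on $[\frac12,\infty)$, and with $k(0)$ large. In the piece $[1,2]\times M_0$ of the symplectization, the part over $\mathcal T$ is $\{1\le n\le2,\ I\le n\}\subset T^*\Sigma\times\mathbb C$. Replace it by
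$$\{1\le f\le2+k(I),\ I\le f\}\subset(V\times\mathbb C,\ \beta+I\,d\varphi).$$
The two sets agree where $I\ge\frac12$.

The function $\hat f=1+(f-1)/(1+k(I))$ extends the symplectization coordinate. Its derivative along the Liouville field is
$$\frac{df(Z)}{1+k}-\frac{(f-1)\,I\,k'}{(1+k)^2}.$$
Since $f(o_i)>2$, this is positive except at the two points $(o_i,0)$, where it vanishes nondegenerately. So $\hat f$ is a Lyapunov function with two critical points, both of index $2$. Their attaching circles lie in $Y\times\{0\}$ and project to parallels of $\gamma_1$ and $\gamma_2$.

The new part of the upper boundary is $\{f=2+k(I),\ I\le2\}$. Each Liouville trajectory in $(V\setminus\Sigma)\times(\mathbb C\setminus0)$ meets $\{f=2+k(I)\}$ exactly once, and meets $\{I=1\}$ exactly once. Following trajectories gives a contactomorphism from the part $I>0$ of the new boundary onto $(V\setminus\{n<1\})\times S^1$.

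Near $I=0$ the boundary lies in the cylindrical end of $V$. There this map is the radial coordinate change $I\mapsto\Lambda I/(2+k(I))$, so it extends smoothly over the axis. Hence the upper boundary is contactomorphic to $M$.

### Step 4. Recognizing the sphere

Attach this cobordism to $X_0$. The result is a six-dimensional Weinstein filling $X$ of $M$, with all critical points of index at most $2$. By Proposition 3 and (1), $X$ is contractible. The dual handles have index at least $4$, so $\pi_1M=\pi_1X=1$.

Remove a small standard ball around a minimum. By Smale's h-cobordism theorem, what remains is diffeomorphic to $S^5\times[0,1]$. Its Weinstein structure is subcritical, hence flexible.

The Weinstein h-cobordism theorem of Cieliebak and Eliashberg [CE, Chapter 14] states that a flexible Weinstein structure on a product cobordism of dimension at least six is homotopic to one without critical points. Therefore $M$ is contactomorphic to the standard $S^5$.

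Every contact form on the standard $S^5$ is induced, up to sign, by a star-shaped hypersurface in $\mathbb R^6$. With Step 2 and Lemma 2, this proves Theorem A. ∎

## 5. Proof of Theorem B

We use Katok's slow-down [K], holes bounded by saddle connections as in Berger–Turaev [BT], and nested periodic discs as in Bowen–Franks and Franks–Young [BF, FY].

Let $\mathbb D=\{I\le1\}$ and $K_m=\frac1m(I-1)\sin m\varphi$. Let $\bar K_m$ be $K_m$ cut off to a thin neighbourhood of $\{I=1\}$. Write $\Phi_H^t$ for Hamiltonian flows.

A *cap of type $m$* is a $C^3$ Hamiltonian $H:\mathbb R/\mathbb Z\times\mathbb D\to\mathbb R$, equal to $K_m$ near $\partial\mathbb D$, such that all periodic points of $\Phi^1_H$ are hyperbolic. We build the hypersurface from two caps and an annulus.

### 5.1. Smooth models with holes

We use three pseudo-Anosov maps of $S^2$. Each has a distinguished fixed singularity with $m$ prongs, and all its other singularities have one prong. To each map we assign a number $\kappa$.

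- **(i)** The map $f_0$ of $T^2/\pm1$ induced by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Here $m=1$, the other three singularities are permuted cyclically, and $\kappa=\frac13$.
- **(ii)** The map $f_0^3$, with $m=1$ and $\kappa=1$.
- **(iii)** For $m\ge3$, a pseudo-Anosov map with one $m$-prong and $m+2$ one-prongs, which exists by [MS]. We pass to a power that fixes every prong, and put $\kappa=1$.

Near each singularity, in flat coordinates $s=(s_1,s_2)$, the map is the time-one map of $\mu s_1s_2$ for some $\mu>0$, followed by an identification of cone neighbourhoods. Replace this Hamiltonian by $\psi(\log|s|)\,s_1s_2$. Here $\psi$ is monotone and equals $\mu$ outside a small neighbourhood of the singularity. It equals $\frac12$ near the distinguished singularity and $\frac\kappa2$ near the others.

Take $\psi'$ and $\psi''$ small. The Hessian is then close to $\psi$ times that of $s_1s_2$. So the derivative of the new map strictly increases the quadratic form $ds_1^2-ds_2^2$ on nonzero vectors. Hence all periodic points off the singularities are hyperbolic.

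At a singularity with $d$ prongs, put $s_2+is_1=\sqrt{4a/d}\,e^{id\alpha/2}$, with $\alpha\in\mathbb R/2\pi\mathbb Z$. The area form is $da\wedge d\alpha$, and $s_1s_2=\frac{2a}d\sin(d\cdot\alpha)$. So the map extends smoothly to the circle $\{a=0\}$, and its periodic points on that circle are hyperbolic saddles.

Blow up all singularities in this way and rescale the area. By Moser's theorem, the resulting surface is symplectomorphic to
$$P=\mathbb D\setminus\bigcup_j\operatorname{int}A_j(\mathbb D),\qquad A_j(z)=c_j+r_jz,$$
for any choice of disjoint round holes in the interior. We can prescribe the collar identifications: $(a,\alpha)=(1-I,-\varphi)$ at $\partial\mathbb D$, and $(a,\alpha)=(r_j^2(I-1),\varphi)$ in the chart $A_j$. In case (i), take three holes with $r_j=\frac25$, indexed by $j=0,1,2$. In case (ii), take $c_0=0$.

We obtain an area-preserving diffeomorphism $g$ of $P$ with only hyperbolic periodic points. Near $\partial\mathbb D$ it satisfies
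$$g=\Phi^1_{K_m},\qquad g\circ A_j=A_{\sigma(j)}\circ\Phi^\kappa_{K_1}.$$
Here $\sigma(j)=j+1 \bmod 3$ in case (i), and $\sigma$ is the identity otherwise.

**A generating Hamiltonian.** Fix a smooth $\chi$ supported in $(\frac1{20},1)$, with $0\le\chi\le\frac{11}{10}$ and $\int\chi=1$. Put $c(t)=\int_0^t\chi$. For $t\in[\frac1{20},1]$, define
$$h_t=\bar K_m+\kappa\chi(t)\sum_jr_j^2\,\bar K_1\circ A_j^{-1},$$
and let $\Psi$ be the map generated over this time interval.

The map $\Psi^{-1}g$ extends over the holes by $A_{\sigma(j)}A_j^{-1}$, and it equals $\Phi_{K_m}^{1/20}$ near $\partial\mathbb D$. By the theorems of Smale and Moser, the group of compactly supported area-preserving diffeomorphisms of a disc is connected. So $\Psi^{-1}g$ is generated over $[0,\frac1{20}]$ by a smooth $h_t$ that equals $\bar K_m$ near $\partial\mathbb D$ and near the ends of the time interval. Altogether, $h$ is smooth and 1-periodic, and $\Phi^1_h=g$ on $P$.

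### 5.2. Filling the holes

Let $U$ be a $C^3$ Hamiltonian, 1-periodic in time and compactly supported in $\operatorname{int}\mathbb D$. For $0\le t\le1$, put
$$(\mathcal LU)_t=\kappa\chi(t)\sum_jr_j^2\;U_{\kappa(j+c(t))}\circ A_j^{-1},$$
where each summand is extended by zero outside its hole. The time-one map of $h+\mathcal LU$ equals $g$ on $P$. Its first return map to each hole is conjugate to the time-one map of $\bar K_1+U$.

In case (i), for $a+b\le3$, the chain rule gives the following bound in supremum norms:
$$\|\partial_t^bD_z^a\mathcal LU\|\le\Big(\frac{11}{30}\Big)^{1+b}\Big(\frac25\Big)^{2-a}\|\partial_t^bD_z^aU\|+C\sum_{b'<b}\|\partial_t^{b'}D_z^aU\| .$$
This system of inequalities is triangular, and its diagonal coefficients are at most $\frac{11}{12}$. Hence
$$U=\sum_{k\ge0}\mathcal L^k(h-\bar K_1)$$
converges in $C^3$. It has compact support in $\operatorname{int}\mathbb D$ and satisfies $\bar K_1+U=h+\mathcal LU$.

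A point of period $q$ for this Hamiltonian lies either in $P$ or in a hole. In the first case it is hyperbolic. In the second case $3$ divides $q$, and the point has the same multipliers as a point of period $q/3$. By induction on $q$, it is hyperbolic. So $\bar K_1+U$ is a cap of type $1$.

With this $U$, the Hamiltonian $h+\mathcal LU$ of case (iii) is a cap $H^m$ of type $m$, for each $m\ge3$.

### 5.3. An annulus

In case (ii), we claim that the isotopy over $[0,\frac1{20}]$ can be chosen to fix a neighbourhood of the central hole pointwise. The only obstruction is a Dehn twist in the annulus between that hole and $\partial\mathbb D$. It vanishes if $g$, extended over the other two holes, has a lift to the universal cover of this annulus with fixed points on both boundary lines.

The map $f_0^3$ is the square of the orientation-reversing map induced by $\left(\begin{smallmatrix}3&2\\2&1\end{smallmatrix}\right)$, which fixes all four singularities. Blow up two of them. A lift of the orientation-reversing map reverses both boundary lines, so it has a fixed point on each. The same is then true of its square. This property persists through the slow-down, which keeps the boundary fixed points fixed. The claim follows.

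Now fill only the two non-central holes, using $U$. In a fixed thin collar of $\partial\mathbb D$, use a cutoff to change $K_1$ into $K_1/(1-\varepsilon\sin\varphi)$. The difference of these two functions is homogeneous of degree two in the flat coordinates, so the change has Hessian $O(\varepsilon)$ in those coordinates. For small $\varepsilon$, the quadratic form argument of §5.1 still applies, and the boundary saddles remain hyperbolic.

After an affine rescaling of the action variable, we obtain $C^3$ Hamiltonians $h^\varepsilon(t,Y,\varphi)$ on the annulus $0\le Y\le1$. Their time-one maps have only hyperbolic periodic points. They are $C^1$-bounded uniformly in $\varepsilon$, and for some function $b(t)$,
$$h^\varepsilon=b(t)+\chi(t)Y\sin\varphi\ \text{ near }Y=0,\qquad h^\varepsilon=\frac{(Y-1)\sin\varphi}{1-\varepsilon\sin\varphi}\ \text{ near }Y=1 .$$

### 5.4. Assembly in $\mathbb C^2$

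Use action-angle coordinates $(I_1,\varphi_1,I_2,\varphi_2)$. Put $t=\varphi_1/2\pi$, $\varphi=\varphi_2-\varphi_1$ and $z=z_2e^{-i\varphi_1}$. The symplectic form is $d(I_1+I_2)\wedge d\varphi_1+dI_2\wedge d\varphi$. So the characteristics of
$$I_1+I_2+\tfrac1{2\pi}H(t,z)=1\tag{8}$$
are the trajectories of the time-periodic Hamiltonian $H$.

Choose $m$ large and then $\delta>0$ small. Put $\varepsilon=1/(2\pi m)$ and $L=1-2\delta$. For $I_2\le1-\delta$, define the hypersurface by (8) with
$$H=\begin{cases}\dfrac Lm\,b(t)+\delta\,\chi(t)\,H^m_{c(t)}\big(z/\sqrt\delta\big),&I_2\le\delta,\\[2mm] \dfrac Lm\,h^\varepsilon\Big(t,\dfrac{I_2-\delta}L,\,m\varphi\Big),&\delta\le I_2\le1-\delta .\end{cases}$$
The two formulas agree near $I_2=\delta$. For large $m$, the function $I_1$ is decreasing in $I_2$ on the second piece, and it reaches $\delta$ at $I_2=1-\delta$.

For $I_1\le\delta$, define a third piece by
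$$I_1+I_2+\tfrac\delta{2\pi}\,H^m_{\varphi_2/2\pi}\big(z_1e^{-i\varphi_2}/\sqrt\delta\big)=1 .$$
Near their common boundary, the equations of the second and third pieces are both equivalent to
$$(I_1-\delta)(1-\varepsilon\sin m\varphi)+(I_2-1+\delta)=0 .$$
So the three pieces form a closed embedded $C^3$ hypersurface.

On the hypersurface (8), the derivative of the left side along the radial field $I_1\partial_{I_1}+I_2\partial_{I_2}$ is
$$1-\tfrac1{2\pi}\big(H-I_2\,\partial_{I_2}H\big)=1+O(1/m)+O_m(\delta).$$
On the third piece the corresponding derivative is $1+O_m(\delta)$. These are positive, so the hypersurface is star-shaped.

Each piece is invariant. The return maps of the first and third pieces are conjugate to that of the cap $H^m$. The return map of the second is an $m$-fold cover of that of $h^\varepsilon$. Hence every closed characteristic is hyperbolic.

Finally, every $n\ge2$ is a sum of twos and threes. Lemma 2 and Theorem A therefore give the second assertion of Theorem B. ∎

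## References

[AM] M. Abreu, L. Macarini, *Dynamical convexity and elliptic periodic orbits for Reeb flows*, Math. Ann. 369 (2017); arXiv:1411.2543.

[BF] R. Bowen, J. Franks, *The periodic points of maps of the disk and the interval*, Topology 15 (1976).

[BT] P. Berger, D. Turaev, *On Herman's positive entropy conjecture*, Adv. Math. 349 (2019).

[CE] K. Cieliebak, Y. Eliashberg, *From Stein to Weinstein and Back*, AMS Colloquium Publications 59, 2012.

[CGG] E. Çineli, V. Ginzburg, B. Gürel, *On the Hofer–Zehnder conjecture for Reeb flows without symmetry*, arXiv:2611.17542.

[DDE] G. Dell'Antonio, B. D'Onofrio, I. Ekeland, *Periodic solutions of elliptic type for strongly nonlinear Hamiltonian systems*, in The Floer Memorial Volume, Birkhäuser, 1995.

[E] I. Ekeland, *An index theory for periodic solutions of convex Hamiltonian systems*, Proc. Sympos. Pure Math. 45 (1986).

[FH] P. Foulon, B. Hasselblatt, *Contact Anosov flows on hyperbolic 3-manifolds*, Geom. Topol. 17 (2013).

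[FM] U. Frauenfelder, A. Moreno, *On doubly symmetric periodic orbits*, arXiv:2301.01803.

[FY] J. Franks, L.-S. Young, *A $C^2$ Kupka–Smale diffeomorphism of the disk with no sources or sinks*, Lecture Notes in Math. 898 (1981).

[G] S. Goodman, *Dehn surgery on Anosov flows*, Lecture Notes in Math. 1007 (1983).

[HT] M. Handel, W. Thurston, *Anosov flows on new three manifolds*, Invent. Math. 59 (1980).

[K] A. Katok, *Bernoulli diffeomorphisms on surfaces*, Ann. of Math. 110 (1979).

[LZ] Y. Long, C. Zhu, *Closed characteristics on compact convex hypersurfaces in $\mathbb R^{2n}$*, Ann. of Math. 155 (2002).

[MS] H. Masur, J. Smillie, *Quadratic differentials with prescribed singularities and pseudo-Anosov diffeomorphisms*, Comment. Math. Helv. 68 (1993).

[T] W. Thurston, *Three-Dimensional Geometry and Topology*, Vol. 1, Princeton University Press, 1997.

[V] S. Vũ Ngọc, *On semi-global invariants for focus-focus singularities*, Topology 42 (2003).
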